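\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}
\newtheorem{theo}{\rm THEOREM}
\newtheorem{cor}{\rm COROLLARY}
\newtheorem{lem}{\rm LEMMA}

\begin{document}
\noindent Number Theory

\begin{center}{\bf Many odd zeta values are linearly independent,\\
uniformly in the level and in the field of coefficients.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\footnotesize\noindent{\bf Abstract -}
We show that $1$ and the non-critical Hurwitz zeta values of denominator $q$
and weight at most $s$ span, over any number field of degree $\kappa$, a space
of dimension at least an absolute constant times
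$(sq/(\kappa\log sq))^{2/3}$. For $q=1$ these are the values of the Riemann
zeta function at odd integers. A similar bound holds in a single weight. In
both the weight and the level, the exponent $2/3$ replaces the exponent $1/2$
of the published bounds.\par}

\bigskip
\noindent 1 - INTRODUCTION. -
Ap\'ery [1] proved that $\zeta(3)$ is irrational, and Fauzan [3] has recently
done the same for $\zeta(5)$. Rivoal [12] and Ball--Rivoal [2] showed that
$1,\zeta(3),\zeta(5),\ldots,\zeta(s)$ span a $\Q$-vector space of dimension
$\gg\log s$, and Fischler [4] raised this to $0.21\sqrt{s/\log s}$ for large
odd $s$. The number of irrationals in this list is
$\gg\sqrt{s\log\log s/\log s}$ by [5], which refines [6] and [8].

These numbers are the level $1$ case of the sums
$$
Z(l,y)=\sum_{\nu\in y+\Z,\ \nu\neq0}\frac{\sgn(\nu)}{\nu^{l}}
\qquad(l\ge2,\ y\in\Q).
$$
Indeed $Z(l,0)$ is $2\zeta(l)$ for odd $l$ and $0$ for even $l$, while
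$Z(l,y)=\zeta(l,y)-(-1)^l\zeta(l,1-y)$ for $0<y<1$. For fixed $l$ and $q\ge3$,
the conjecture of Chowla and Milnor [7], [11] predicts that the $Z(l,a/q)$ span
a space of dimension $\varphi(q)/2$, and J.~Li [10] obtains
$\gg\sqrt{q/(l\log q)}$ when $l\log q=o(q)$. This note proves one estimate
covering both directions and all number fields.

\begin{theo}
There is an absolute constant $c>0$ with the following property. Let
$s\ge e\ge2$ and $q\ge1$ be integers, put $m=s-e+1$, and let $K\subset\C$ be a
number field of degree $\kappa$. Then
$$
\dim_K\Big(K+\sum_{l=e}^{s}\ \sum_{a=0}^{q-1}K\,Z(l,a/q)\Big)
\ \ge\ c\left(\frac{mq}{\kappa\,e\log(2mq)}\right)^{2/3}.
$$
\end{theo}

\begin{cor}
With absolute implied constants, for odd $s\ge3$,
$$
\dim_K\big(K+K\,\zeta(3)+K\,\zeta(5)+\cdots+K\,\zeta(s)\big)
\gg\Big(\frac{s}{\kappa\log s}\Big)^{2/3},
$$
and for $l\ge2$ and $q\ge3$,
$$
\dim_K\Big(K+\sum_{\gcd(a,q)=1}K\,Z(l,a/q)\Big)
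\gg\Big(\frac{q}{\kappa\,l\log q}\Big)^{2/3}.
$$
If $K$ contains the values of the characters modulo $q$, Theorem 1 also holds
with the $Z(l,a/q)$ replaced by the $L(l,\chi)$, where $\chi$ runs through the
characters modulo $q$ with $\chi(-1)=-(-1)^l$.
\end{cor}

The expected exponent is $1$, and we fall short of it: we do not prove that a
positive proportion of the $\zeta(2k+1)$ are irrational. The preprint [15]
derives the algebraic independence of these numbers from a general period
theorem announced elsewhere. We have not checked that announcement and make no
use of it.

Our starting point is Fischler's method [4]. Two of its features are kept:
derivatives of high order furnish many linear forms, and their denominators are
of size $s^{O(n)}$, against $\exp(O(sn))$ in [12]. We add to them the dilations
which turn $\zeta(l)$ into $d^{\,l}\zeta(l)$. These were used by Zudilin [14],
Sprang, Fischler--Sprang--Zudilin [6] and Lai--Yu [8] to eliminate zeta values.
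Here each dilation is given its own polynomial factor. For integers $d\ge1$,
$0\le b<q$ and $n\ge1$, consider
$$
\La=\frac1d\Big(\frac bq+\Z\Big),\qquad
F_\La(t)=\sum_{\al\in\La,\ |\al|>4n}\frac{\sgn(\al)}{(\al-t)^{e}}.
$$
We shall expand the derivatives of $PF_\La$, for suitable polynomials $P$, at
the points of $\frac1q\Z\cap[-n,n]$. (Poles of order $e$ remove the weights
below $e$, as in [13].) Allowing all $d\le D$ multiplies the logarithmic height
by about $D$, but it multiplies the number of classes of poles modulo $\Z$ by
about $D^2$. Lemma 4 shows that this number of classes is what matters. A space
of dimension $\delta$ therefore requires only $D\asymp\sqrt\delta$, and this
is the source of the exponent $2/3$.

The conclusion comes from the following variant of Siegel's criterion. Its
proof, given at the end of \S2, is an interpolation determinant argument in the
manner of Laurent [9]. Determinants also play the main role in [3] and [5].

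\medskip
\noindent LINEAR INDEPENDENCE CRITERION.
{\it Let $\te_1=1,\te_2,\ldots,\te_\delta$ be a basis of a $K$-subspace $W$ of
$\C$, and let $\eta,\sigma>0$. Suppose that for every large $n$ we are given an
integer $M\asymp n$ and a finite set $\mathcal G_n\subset W^M$ such that:
\begin{itemize}
\item[i)] the coordinates in the basis $(\te_\la)$ of the entries of the
vectors of $\mathcal G_n$ become algebraic integers after multiplication by a
positive integer independent of $n$, and all their conjugates have modulus at
most $\exp(\eta n+o(n))$;
\item[ii)] there is a subspace of $\C^M$ of dimension at most $M/2$ which is at
distance at most $\exp((\eta-\sigma)n+o(n))$ from every vector of
$\mathcal G_n$;
\item[iii)] the $K$-span of $\mathcal G_n$ contains $K^M$.
\end{itemize}
Then $\delta\ge\sigma/(2\kappa\eta)$.}

\bigskip
\noindent 2 - AUXILIARY RESULTS. -
Let $W$ be the space in Theorem 1, and fix a $K$-basis
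$\te_1=1,\te_2,\ldots,\te_\delta$ of it. Put
$$
B=\lceil m/2\rceil,\qquad D=\lceil5\sqrt\delta\,\rceil,\qquad
N=10\,eDn,\qquad M=B(2qn+1).
$$
Only $n$ tends to infinity. The constants $C_1,C_2$ are absolute, whereas
constants implied by $O(\cdot)$ may depend on everything except $n$. From now
on $\La$ runs through the progressions above with $1\le d\le D$ and
$0\le b<q$. We write $\La_n=\La\cap[-4n,4n]$ and
$\partial_i=\frac1{i!}\,(d/dt)^i$. For $\tau\in\frac1q\Z$ with $|\tau|\le2n$,
set
$$
h_{\La,\tau}(t)=\sum_{\al\in\La_n,\ \al\ne\tau}
\frac{\sgn(\al-\tau)}{(\al-t)^e}.
$$

\begin{lem}
There are polynomials $f_{\La,\tau,\la}\in K[x]$, independent of $n$ and
depending on $\tau$ only modulo $\Z$, such that
$$
F_\La(t)\equiv\sum_{\la=1}^{\delta}\te_\la\,f_{\La,\tau,\la}(t-\tau)
-h_{\La,\tau}(t)\pmod{(t-\tau)^{2B-1}}.
$$
\end{lem}
{\sl Proof.} -
If $|\al|>4n$ then $\sgn(\al)=\sgn(\al-\tau)$. Hence, for small $x$,
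\begin{align*}
(F_\La+h_{\La,\tau})(\tau+x)
&=\sum_{\al\in\La,\ \al\ne\tau}\frac{\sgn(\al-\tau)}{(\al-\tau-x)^e}\\
&=\sum_{i\ge0}\binom{e+i-1}{i}d^{\,e+i}\,Z\Big(e+i,\frac bq-d\tau\Big)x^i.
\end{align*}
The coefficients with $i\le2B-2$ belong to $W$, because $e+2B-2\le s$. It
remains to write them in the basis $(\te_\la)$.

\medskip
We now choose the polynomial factors. For an integer $L\ge0$ let
$$
G_L=\prod_{p\nmid q}p^{\max(0,\lfloor L/p\rfloor-2B)},
$$
the product being over primes, and put
$$
\Pi_\La(t)=\frac1{G_{\#\La_n}}\prod_{\al\in\La_n}qd\,(t-\al),\qquad
Q_j(t)=\frac1{G_j}\prod_{i=0}^{j-1}(qt-i).
$$
Call a polynomial $P$ \emph{integral} if $\partial_iP(\tau)\in\Z$ for all
$\tau\in\frac1q\Z$ and $0\le i\le2B-2$. By Leibniz's formula, a product of
integral polynomials is integral.

\begin{lem}
For $0\le j<N$ and $\al\in\La_n$, the polynomials $Q_j$, $\Pi_\La^eQ_j$ and
$\Pi_\La^eQ_j/(t-\al)^e$ are integral. On the disc $|t|\le4n$ their modulus is
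at most $E=(2Bq)^{C_2N}$.
\end{lem}
{\sl Proof.} -
Let $L=\#\La_n$, so that $8dn\le L\le8dn+1$. At $\tau\in\frac1q\Z$, the numbers
$qd(\tau-\al)$ are $L$ consecutive terms of a progression of integers with
difference $q$. A prime $p\nmid q$ divides at least $\lfloor L/p\rfloor$ of
them. A Taylor coefficient at $\tau$, of order at most $2B-2$, of $G_L\Pi_\La$
or of $G_L\Pi_\La/(t-\al)$ is an integer combination of products of these
numbers, each omitting fewer than $2B$ factors. It is therefore divisible by
$G_L$. So $\Pi_\La$ and $\Pi_\La/(t-\al)$ are integral. The same argument, with
consecutive integers, applies to $Q_j$.

By the estimates of Mertens and Chebyshev, and since
$\sum_{p\mid q}\log p\le\log q$, we have for every $L\ge1$
$$
\log G_L\ge\sum_{p\le L/(3B),\ p\nmid q}\Big(\frac Lp-3B\Big)\log p
\ge L\log L-C_1L\log(2Bq).
$$
On the disc, $|qd(t-\al)|\le8qdn\le qL$. Thus $\Pi_\La$ and $\Pi_\La/(t-\al)$
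are bounded by $q^L(2Bq)^{C_1L}$. For $1\le j<N$, since $(1+4qn/j)^j$ increases
with $j$ and $4n\le N$,
$$
|Q_j(t)|\le(1+4qn/j)^j(2Bq)^{C_1j}\le(1+q)^N(2Bq)^{C_1N}.
$$
We conclude by noting that $eL\le N$.

\medskip
To a function $g$ holomorphic near $[-n,n]$, attach the vector
$$
J(g)=\big(\partial_ig(\tau)\big)_{\tau\in\frac1q\Z\cap[-n,n],\ 0\le i<B}
\in\C^M.
$$
Let $\mathcal G_n$ be the set of the $J(g)$, where $g$ is one of the functions
\begin{equation}\label{fam}
Q_j\quad(0\le j<N),\qquad
\partial_\be\big(\Pi_\La^eQ_jF_\La\big)
\quad\big(0\le\be<B,\ \deg(\Pi_\La^eQ_j)<N\big).
\end{equation}
By Lemma 1, $\mathcal G_n\subset W^M$. The next lemma controls the size of
these vectors.

\begin{lem}
The sets $\mathcal G_n$ satisfy conditions i) and ii) of the criterion with
$\eta=10\,C_2\,eD\log(2Bq)$ and $\sigma=Bq$.
\end{lem}
{\sl Proof.} -
Note that $E=\exp(\eta n)$. The Taylor coefficients at $\tau\in[-n,n]$ of the
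polynomials of Lemma 2 are at most $E$, by Cauchy's inequality. This gives i)
for $g=Q_j$. For $g=\partial_\be(PF_\La)$ with $P=\Pi_\La^eQ_j$, the coordinate
of index $\la$ of $\partial_ig(\tau)$ is
$$
\binom{i+\be}{i}\,\partial_{i+\be}\Big(P(t)f_{\La,\tau,\la}(t-\tau)
-\mathbf 1_{\la=1}\,P(t)h_{\La,\tau}(t)\Big)_{|t=\tau}.
$$
Here $i+\be\le2B-2$, the $f_{\La,\tau,\la}$ range over a finite set independent
of $n$, and $Ph_{\La,\tau}$ is a sum of at most $N$ polynomials
$\pm P/(t-\al)^e$. Condition i) follows from Lemma 2.

For $|t|\le4n-1$ we have $|F_\La(t)|\le2\sum_{k\ge0}(1+k/d)^{-2}$. So each
function $g$ in (\ref{fam}) is holomorphic and $O(E)$ on $|t|\le4n-2$, and
$4n-2\ge3(n+1)$ for $n\ge5$. Let $T=\lfloor M/2\rfloor$, and let $g_T$ be the
Taylor polynomial of $g$ at $0$ of degree $<T$. Then $g-g_T=O(3^{-T}E)$ on
$|t|\le n+1$, and the same bound holds for the entries of $J(g)-J(g_T)$. All
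the $J(g_T)$ lie in one subspace of dimension at most $T$. Since $T\ge Bqn$,
this proves ii).

\medskip
It remains to prove a non-vanishing statement. It takes the place of
Shidlovsky's lemma in [4].

\begin{lem}
For $n$ large enough, the $K$-span of $\mathcal G_n$ contains $K^M$.
\end{lem}
{\sl Proof.} -
Suppose not. Then some $K$-linear form on $W^M$ vanishes on $\mathcal G_n$ but
not on $K^M$. Let $a_{\la,\tau,i}$ be its coefficient on the coordinate of
index $\la$ of the entry $(\tau,i)$, and put
$$
R=(R_1,\ldots,R_\delta),\qquad
R_\la(t)=\sum_{\tau,i}\frac{a_{\la,\tau,i}}{(t-\tau)^{i+1}}.
$$
Then $R_1\ne0$. Vanishing on the $J(Q_j)$ means that
$\sum_\tau\Res_\tau(R_1P)=0$ whenever $\deg P<N$. Hence
\begin{equation}\label{deg}
\deg R_1\le-N-1.
\end{equation}
We shall find a recurrence with coefficients of small degree satisfied by the
polar parts of $R$, and then show that one of its coefficients has too many
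zeros.

\smallskip
{\sl First step: the recurrence.}
Put $A=Bq\sum_{d=2}^D\varphi(d)$. At least $D^2(1-\sum_pp^{-2})\ge D^2/2$ pairs
of integers in $[1,D]^2$ are coprime. Therefore
$\sum_{d=2}^D\varphi(d)\ge D^2/4-1/2\ge D^2/8$, and $A>3\delta Bq$.

We look for $p_0,\ldots,p_n\in K[t]$ of degree $<A$ such that each of the
$\delta$ functions $\sum_jp_j(t)R_\la(t+j)$ has no pole. The possible poles lie
in $\frac1q\Z\cap[-2n,n]$ and have order at most $B$. This gives
$\delta B(3qn+1)$ homogeneous linear equations in $A(n+1)$ unknowns, so there
is a non-zero solution, which we fix. We assume $n$ so large that
$N-A\ge e(9Dn+1)$. By (\ref{deg}),
\begin{equation}\label{rec1}
\sum_{j=0}^np_j(t)R_1(t+j)=0.
\end{equation}

\smallskip
{\sl Second step: another solution.}
Fix $\La$ and let $\mathcal A=K[x]/(x^B)$. We claim that there is a family
$(\mu_\al)_{\al\in\La}$ in $\mathcal A$ such that
\begin{gather}
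\mu_\al=\sgn(\al)R_1(\al+x)\quad\text{for }|\al|>4n,\label{tail}\\
\sum_{j=0}^np_j(\al+x)\,\mu_{\al+j}=0\quad\text{for all }\al\in\La.
\label{rec2}
\end{gather}

Let $U=(U_\la)\in K(t)^\delta$ have poles of order at most $B$, all in
$\frac1q\Z\cap[-2n,2n]$. For $0\le\be<B$ and $P\in K[t]$, define
$$
\phi_{U,\be}(P)=\sum_\tau\Res_{t=\tau}\Big(\sum_{\la=1}^\delta
U_\la\,\partial_\be\big(P(t)f_{\La,\tau,\la}(t-\tau)\big)
-U_1\,\partial_\be\big(Ph_{\La,\tau}\big)\Big).
$$
Suppose that there are constants $c_{\al,\be,i}\in K$, zero for
$\al\notin[-5n,4n]$, such that
$$
\phi_{U,\be}(P)=\sum_{\al\in\La}\ \sum_{i=0}^{e-1}c_{\al,\be,i}\,
\partial_iP(\al)\qquad(0\le\be<B,\ \deg P<N').
$$
We then say that $U$ has, in degree $<N'$, the \emph{symbol}
$$
\al\longmapsto\sum_{\be=0}^{B-1}(-1)^{\be+e}c_{\al,\be,e-1}\,x^\be\in\mathcal A.
$$
The set $\La\cap[-5n,4n]$ has at most $9Dn+1$ points. By Hermite interpolation,
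the symbol is therefore unique when $N'\ge N-A$. We need three facts.

(a) By Lemma 1, $\phi_{R,\be}(P)$ is the value of our linear form on
$J(\partial_\be(PF_\La))$. So it vanishes on the multiples of $\Pi_\La^e$ of
degree $<N$. Thus $R$ has in degree $<N$ a symbol supported on $\La_n$. We
define $\mu_\al$ to be this symbol for $\al\in\La_n$, and we define it by
(\ref{tail}) for the other $\al$.

(b) If $U$ has the symbol $(u_\al)$ in degree $<N'$, then $tU$ has the symbol
$((\al+x)u_\al)$ in degree $<N'-1$. Indeed
$t\,\partial_\be g=\partial_\be(tg)-\partial_{\be-1}g$, whence
$$
\phi_{tU,\be}(P)=\phi_{U,\be}(tP)-\phi_{U,\be-1}(P),
$$
with terms of index $-1$ read as $0$. The coefficient of
$\partial_{e-1}P(\al)$ on the right is
$\al\,c_{\al,\be,e-1}-c_{\al,\be-1,e-1}$.

(c) For $0\le j\le n$, the tuple $U=R(t+j)$ has in degree $<N$ the symbol
\begin{equation}\label{shift}
\al\longmapsto
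\begin{cases}
\mu_{\al+j}&\text{if }|\al|\le4n,\\
\mu_{\al+j}-\sgn(\al)R_1(\al+j+x)&\text{if }|\al|>4n.
\end{cases}
\end{equation}
To see this, let $\widetilde P(t)=P(t-j)$ and
$\Gamma_j=\La\cap\big([-4n,-4n+j)\cup(4n,4n+j]\big)$. For $|\tau|\le n$ we have
$f_{\La,\tau-j,\la}=f_{\La,\tau,\la}$ and
$$
h_{\La,\tau-j}(t-j)=h_{\La,\tau}(t)+\sum_{\gamma\in\Gamma_j}(\gamma-t)^{-e}.
$$
The last sum does not depend on $\tau$. Replace $t$ by $t-j$ in the definition
of $\phi_{U,\be}$ and apply the residue theorem. By (\ref{deg}) there is no
residue at infinity, and we get
$$
\phi_{U,\be}(P)=\phi_{R,\be}(\widetilde P)+\sum_{\gamma\in\Gamma_j}
\Res_{t=\gamma}\Big(R_1\,\partial_\be\big(\widetilde P(t)(\gamma-t)^{-e}\big)\Big).
$$
After integration by parts, the residue at $\gamma$ is a combination of the
$\partial_iP(\gamma-j)$ with $i<e$, in which $\partial_{e-1}P(\gamma-j)$ has
the coefficient $(-1)^{\be+e}\partial_\be R_1(\gamma)$. Hence the symbol of $U$
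at $\al$ is
$$
\mathbf 1_{\al+j\in\La_n}\,\mu_{\al+j}
+\mathbf 1_{\al+j\in\Gamma_j}\,R_1(\al+j+x).
$$
In view of (\ref{tail}), this equals (\ref{shift}).

Now take $U=\sum_jp_j(t)R(t+j)$. It has no pole, so all the $\phi_{U,\be}$
vanish and its symbol in degree $<N-A$ is zero. Computing this symbol by (b)
and (c), and using (\ref{rec1}), we obtain (\ref{rec2}).

\smallskip
{\sl Third step: counting zeros.}
Let $\mathcal C$ be a class modulo $\Z$ contained in $\frac1{dq}\Z$ for some
$d\le D$, but not in $\frac1q\Z$. There are $q\sum_{d=2}^D\varphi(d)=A/B$ such
classes, and each lies in one of the progressions $\La$. Let $\mathcal S$ be
the $K$-vector space of the solutions $\mathcal C\to\mathcal A$ of the
recurrence (\ref{rec2}) which vanish for all sufficiently large $\al$.

The function $R_1$ has no pole on $\mathcal C$. By (\ref{rec1}), (\ref{tail})
and (\ref{rec2}), the family $\nu_\al=R_1(\al+x)-\mu_\al$ belongs to
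$\mathcal S$. For $\al<-4n$ it equals $2R_1(\al+x)$, which is a unit of
$\mathcal A$ for all but finitely many $\al$, since $R_1\neq0$. So
$\nu,x\nu,\ldots,x^{B-1}\nu$ are linearly independent, and
$\dim\mathcal S\ge B$.

Let $k$ be the least index with $p_k\ne0$. Let $\mathcal S_\al$ be the subspace
of solutions vanishing at all points $>\al$. If $\xi\in\mathcal S_\al$, the
recurrence at $\al-k$ reads $p_k(\al-k+x)\,\xi_\al=0$. Hence
$\dim(\mathcal S_\al/\mathcal S_{\al-1})$ is at most the order of vanishing of
$p_k$ at $\al-k$. The $\mathcal S_\al$ have union $\mathcal S$ and intersection
$0$. It follows that $p_k$ has at least $B$ zeros in $\mathcal C$, counted with
multiplicity. Summing over the $A/B$ classes gives $\deg p_k\ge A$, a
contradiction.

\medskip
\noindent{\sl Proof of the criterion.} -
Write the matrix whose columns are the vectors of $\mathcal G_n$ as
$X=\sum_\la\te_\la X_\la$, where the $X_\la$ have entries in $K$. Among the
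rows of $X_2,\ldots,X_\delta$, choose a basis $Y$ of the space they span. By
iii), the $M$ rows of $X_1$ together with those of $Y$ are linearly
independent. So they have a non-zero minor $\Delta\in K$ of maximal order
$r\le\delta M$. By i), every conjugate of $\Delta$ has modulus at most
$\exp(\delta M\eta n+o(n^2))$, and $\Delta$ has a denominator $\exp(O(n))$.

The rows of $X-X_1$ are complex combinations of those of $Y$. We may therefore
replace $X_1$ by $X$ without changing $\Delta$. By ii), $X=X'+X''$, where $X'$
has rank at most $M/2$ and entries at most $\exp(\eta n+o(n))$, and $X''$ has
entries at most $\exp((\eta-\sigma)n+o(n))$. Expand $\Delta$ by multilinearity
in these $M$ rows. Each non-zero term among the $2^M$ terms takes at least
$M/2$ rows from $X''$. Hence
$$
|\Delta|\le\exp\big(\delta M\eta n-\tfrac12M\sigma n+o(n^2)\big).
$$
The norm of a non-zero algebraic integer is at least $1$ in absolute value, so
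$\frac12M\sigma n\le\kappa\delta M\eta n+o(n^2)$. Divide by $Mn$ and let $n$
tend to infinity.

\bigskip
\noindent 3 - PROOF OF THEOREM 1. -
By Lemmas 3 and 4, the criterion applies to the sets $\mathcal G_n$. It gives
$$
\delta\ge\frac{Bq}{20\,C_2\,\kappa\,eD\log(2Bq)}.
$$
Since $D\le6\sqrt\delta$ and $m/2\le B\le m$, we deduce that
$$
\delta^{3/2}\ge\frac{mq}{240\,C_2\,\kappa\,e\log(2mq)},
$$
which is Theorem 1.

The first inequality of Corollary 1 is the case $q=1$, $e=2$. For the second,
take $e=s=l$. We must check that the $Z(l,a/q)$ with $\gcd(a,q)=1$ span all the
others over $\Q$. Let $y$ have exact denominator $q'$, and let $p$ be a prime
with $pq'\mid q$. In the relation
$$
p^{\,l}Z(l,y)=\sum_{j=0}^{p-1}Z\big(l,(y+j)/p\big),
$$
all the arguments on the right have exact denominator $pq'$, with one exception
when $p\nmid q'$. The exceptional argument has denominator $q'$, and modulo
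$\Z$ it is the image of $y$ under a permutation $\omega$ of these fractions.
The operator $p^{\,l}-\omega$ is invertible over $\Q$. In both cases the values
of exact denominator $q'$ are thus spanned by those of exact denominator $pq'$,
and descending induction on $q'$ concludes. The last assertion of the corollary
follows from this, from the orthogonality of characters, and from
$$
\sum_{a\bmod q}\chi(a)Z(l,a/q)=q^{\,l}\big(1-(-1)^l\chi(-1)\big)L(l,\chi).
$$

\bigskip
\centerline{\bf References}
\medskip
{\small\noindent
$[1]$ R. Ap\'ery, \textit{Irrationalit\'e de $\zeta(2)$ et $\zeta(3)$},
Ast\'erisque \textbf{61}, 11--13 (1979).\\
$[2]$ K. Ball and T. Rivoal, \textit{Irrationalit\'e d'une infinit\'e de valeurs
de la fonction z\^eta aux entiers impairs}, Invent. Math. \textbf{146},
193--207 (2001).\\
$[3]$ A. Fauzan, \textit{$\zeta(5)$ is irrational}, preprint,
doi:10.5281/zenodo.22826419 (2026).\\
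$[4]$ S. Fischler, \textit{Linear independence of odd zeta values using
Siegel's lemma}, arXiv:2109.10136.\\
$[5]$ S. Fischler, L. Lai, J. Sprang and W. Zudilin, \textit{Many more odd zeta
values are irrational}, arXiv:2611.16156.\\
$[6]$ S. Fischler, J. Sprang and W. Zudilin, \textit{Many odd zeta values are
irrational}, Compositio Math. \textbf{155}, 938--952 (2019).\\
$[7]$ S. Gun, M. R. Murty and P. Rath, \textit{On a conjecture of Chowla and
Milnor}, Canad. J. Math. \textbf{63}, 1328--1344 (2011).\\
$[8]$ L. Lai and P. Yu, \textit{A note on the number of irrational odd zeta
values}, Compositio Math. \textbf{156}, 1699--1717 (2020).\\
$[9]$ M. Laurent, \textit{Sur quelques r\'esultats r\'ecents de transcendance},
Ast\'erisque \textbf{198--200}, 209--230 (1991).\\
$[10]$ J. Li, \textit{Dimension and irrationality in Chowla--Milnor spaces},
arXiv:2612.44802.\\
$[11]$ J. Milnor, \textit{On polylogarithms, Hurwitz zeta functions, and the
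Kubert identities}, Enseign. Math. \textbf{29}, 281--322 (1983).\\
$[12]$ T. Rivoal, \textit{La fonction z\^eta de Riemann prend une infinit\'e de
valeurs irrationnelles aux entiers impairs}, C. R. Acad. Sci. Paris S\'er. I
Math. \textbf{331}, 267--270 (2000).\\
$[13]$ T. Rivoal, \textit{Irrationalit\'e d'au moins un des neuf nombres
$\zeta(5),\zeta(7),\ldots,\zeta(21)$}, Acta Arith. \textbf{103}, 157--167
(2002).\\
$[14]$ W. Zudilin, \textit{One of the odd zeta values from $\zeta(5)$ to
$\zeta(25)$ is irrational. By elementary means}, SIGMA \textbf{14}, 028
(2018).\\
$[15]$ \textit{Joint algebraic independence of Gamma values, prime logarithms,
odd zeta and even beta values}, preprint, arXiv:2612.21001.\par}

\end{document}
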